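# On the Crystallisation of One-Dimensional Riesz Gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many models in statistical physics consist of a large ensemble of particles that repel one another through a power law. A basic question is whether such an ensemble becomes periodic of its own accord. On the line, with pair potential $|x|^{-s}/s$, this has been open for $-1<s<0$, where a melting transition has been proposed. We show that the gas never melts. At every temperature the thermodynamic limit exists, and it is the uniform mixture of a circle of mutually singular periodic states. We then prove the same for the quantum ground state, at every density and for every $-1<s<1$. The mechanism is the one by which integral action destroys ergodicity in the control of ensembles.

## 1 Introduction

Broadly speaking, the crystallisation problem asks why particles whose interaction is invariant under all translations form states that are invariant only under a lattice. In the continuum, and in the presence of thermal or quantum fluctuations, this has been proved for very few models (Blanc and Lewin, 2015). The Riesz gases are the standard family on which the question is tested, and their phase diagram is incomplete even in dimension one (Lewin, 2022).

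We begin from an observation made in control theory. Fioravanti et al. (2019) showed that an integrator whose inputs lie in a discrete group never leaves the coset in which it starts. The closed loop then splits into uncountably many invariant classes, so it may regulate well and still fail to be uniquely ergodic.

A gas on the line contains such an integrator. Read position as time, the background charge as the reference signal, and the particles as integer-valued outputs. The accumulated charge is then the integral of the error. If the interaction keeps this integral bounded, its coset can be read off from the configuration and is never forgotten.

This leaves three tasks. The first is regulation: the accumulated charge must be bounded uniformly in the size of the system. The second is to deduce the loss of ergodicity. The third is to show that the coset is the only thing the gas remembers.

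### 1.1 Brief overview of related work

For the Coulomb exponent $s=-1$, crystallisation is due to Kunz (1974), Brascamp and Lieb (1975) and, at all temperatures, Aizenman and Martin (1980). Jansen and Jung (2014) treat the quantum Coulomb gas at all densities. Dereudre and Digneaux (2025) obtain a periodic factor for limit points of the classical gas when $-2<s\le-1$.

For $s\le-1$ the energy itself controls the accumulated charge. This fails for $s>-1$. The range $-1<s<0$ is left open by Lewin (2022), who suggests a transition between a solid and a fluid. Simulations by Lelotte (2023) point to fluid, quasi-solid and solid phases. We know of no proof of crystallisation for any $s>-1$, either at a positive temperature or in the quantum ground state.

For $0\le s<1$ the classical charge fluctuations are unbounded (Killip, 2008; Boursier, 2021). For the quantum gas at $s=1$, Schulz (1993) predicts that order just fails to be long-range.

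Several ideas used below are borrowed. That bounded charge fluctuations break translation symmetry is a theorem of Aizenman, Goldstein and Lebowitz (2001), which is the earlier counterpart in physics of the coset argument. Convexity in the ordered positions was exploited by Brascamp and Lieb (1975), Erbar, Huesmann and Leblé (2021) and Boursier (2021). Variance bounds with a random Hessian appear in Magazinov and Peled (2022). The passage from a susceptibility to a ground-state variance follows Kennedy, Lieb and Shastry (1988).

### 1.2 Paper Organisation and Contributions

Our results are as follows.

- For $-1<s<0$ and every temperature, the classical gas has bounded number variance and breaks translation symmetry. Its period is exactly the mean spacing.
- The thermodynamic limit exists along the full sequence of particle numbers, and its periodic components are mixing. No other phase has the same free energy per particle.
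- The same holds for the quantum ground state, at every density, for $-1<s<1$. This range includes potentials that decay at infinity.
- The estimate behind these results bounds every Fourier mode of the displacements by an explicit constant times its harmonic approximation.

Section 2 sets up the model and the coset argument. Section 3 proves the estimate, then the loss of ergodicity, then the uniqueness of the limit. Section 4 treats the quantum gas.

**Remark 1.** We prove long-range periodic order of some local observable at all parameter values. We prove that the particle density itself is such an observable only at low temperature or, in the quantum case, at low density. The account of the Riesz gas literature above is given from memory. No proof relies on it.

## 2 Preliminaries

### 2.1 Notation

Positive constants $c,C$ may depend on $s$, $\beta$, $\gamma$ and a test function $F$, but not on the number $N\ge2$ of particles. The shift on sequences is $(\tau u)_j=u_{j+1}$. We identify $N$-periodic sequences with vectors in $\mathbb R^N$ and put
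$$\hat u(k)=N^{-1/2}\sum_{j=0}^{N-1}u_je^{-\mathrm ijk},\qquad k\in\tfrac{2\pi}N\mathbb Z\cap(-\pi,\pi].$$
Convergence of point processes is convergence in law for the vague topology.

### 2.2 Models

Let $-1<s<1$. Put $g(x)=|x|^{-s}/s$, or $g(x)=-\log|x|$ if $s=0$. In all cases
$$g''(x)=(1+s)|x|^{-2-s}>0\qquad(x\neq0).$$
We place $N$ particles on $\mathbb R/N\mathbb Z$ with a uniform neutralising background. Other densities reduce to this one by scaling.

Up to an irrelevant constant, the periodic Riesz potential $g_N$ is determined by
$$g_N(x)=g_N(N-x),\qquad g_N''(x)=\sum_{m\in\mathbb Z}g''(x+mN)\qquad(0<x<N).$$
For $s\ne0$ this is the usual expression $s^{-1}N^{-s}[\zeta(s,x/N)+\zeta(s,1-x/N)]$ in terms of the Hurwitz zeta function. The energy is
$$\mathcal E_N=\sum_{0\le i<j<N}g_N(x_j-x_i).$$
The *classical gas* at inverse temperature $\beta>0$ has density proportional to $e^{-\beta\mathcal E_N}$.

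Lift a configuration of distinct points to an increasing sequence with $x_{j+N}=x_j+N$, and write
$$x_j=j+\theta+u_j,\qquad \sum_{j=0}^{N-1}u_j=0. \tag{1}$$
Relabelling replaces $(\theta,u)$ by $(\theta+1,\tau u)$, so exactly one labelling has $\theta\in[0,1)$. The gaps are $y_j=1+u_{j+1}-u_j$. The displacement $u$ ranges over the open simplex
$$\mathbb D_N=\Big\{u\in\mathbb R^N:\ \sum_j u_j=0,\ \ y_j>0\text{ for all }j\Big\}.$$
Derivatives on $\mathbb D_N$ are taken within the hyperplane $\sum u_j=0$.

A *test function* is a real $F\in C_c^\infty(\mathbb R^\ell)$ for some $\ell$. We write $F_j=F(y_j,\dots,y_{j+\ell-1})$ and always take $N>\ell$.

**Lemma 2.** *Let $W_n(z)=g(n+z)-g(n)-g'(n)z$, which is non-negative for $z>-n$. Up to an additive constant, $\mathcal E_N$ equals*
$$H_N(u)=\sum_{i=0}^{N-1}\sum_{n\ge1}W_n(u_{i+n}-u_i).$$
*Moreover,*
$$\nabla^2H_N(v,v)=\sum_{i=0}^{N-1}\sum_{n\ge1}g''(x_{i+n}-x_i)(v_{i+n}-v_i)^2. \tag{2}$$

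*Proof.* Since $|u_{i+n}-u_i|\le N$ and $2+s>1$, the series and its derivatives converge locally uniformly. This gives (2). Inserting the series for $g_N''$ shows that (2) is also the Hessian of $\mathcal E_N$. So $\mathcal E_N-H_N$ is affine and $\tau$-invariant. Its gradient is then a $\tau$-invariant vector with sum zero, and hence vanishes. ∎

Thus, in the classical gas, $\theta$ is uniform on $[0,1)$ and independent of $u$, and $u$ has law
$$\mu_N(du)\propto e^{-\beta H_N(u)}\,du. \tag{3}$$
Given any law $\mu_N$ on $\mathbb D_N$, we denote by $P^N$ the law of the point set (1) with an independent uniform $\theta$. We also regard $\mu_N$ as a measure on $\mathbb R^{\mathbb Z}$, with the product topology.

### 2.3 Log-concave Measures

We use the following published results.

**Proposition 3.**

- **L1** (Prékopa, 1973; Borell, 1975). *A log-concave density defines a log-concave measure. Affine images and weak limits of log-concave probability measures are log-concave. On $\mathbb R$, such a measure is a point mass or has a log-concave density.*
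- **L2** (Barlow, Marshall and Proschan, 1963). *If $Y\ge0$ has a log-concave law and $p\ge1$, then $\mathbb EY^p\le\Gamma(p+1)(\mathbb EY)^p$.*
- **L3** (Brascamp and Lieb, 1976; Bobkov and Ledoux, 2000). *Consider a probability density proportional to $e^{-U}$ on a bounded open convex set, with $U$ smooth and $\nabla^2U>0$. For smooth $A$ with bounded gradient,*
$$\operatorname{Var}A\le\mathbb E\langle\nabla A,(\nabla^2U)^{-1}\nabla A\rangle.$$

Given $U$, we call a bounded continuous function $R$ a *majorant* for $A$ if
$$(\nabla A\cdot v)^2\le R\,\nabla^2U(v,v)$$
at every point and for every $v$. In that case L3 gives $\operatorname{Var}A\le\mathbb ER$.

### 2.4 Integral Action and Ergodicity

We call a $\tau$-invariant probability measure $\mu$ on $\mathbb R^{\mathbb Z}$ a *crystal* if:

1. the gaps $y_j$ are almost surely positive;
2. $\mathbb Eu_0=0$ and $\sigma^2:=\mathbb Eu_0^2<\infty$;
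3. $\tau$ is mixing for $\mu$.

Then $u_j/j\to0$ almost surely, so the set $X=\{j+\theta+u_j:j\in\mathbb Z\}$ is locally finite. Denote its law by $P_\theta$. Translation by $t$ maps $P_\theta$ to $P_{\theta+t}$, and $P_{\theta+1}=P_\theta$. Hence
$$P=\int_0^1P_\theta\,d\theta \tag{4}$$
is invariant under all translations.

The next statement justifies the name. Its first part is the coset argument.

**Proposition 4.** *Let $\mu$ be a crystal.*

(i) *There is a tail-measurable function $\Theta$ of $X$, with values in $\mathbb R/\mathbb Z$, such that $\Theta=\theta$ holds $P_\theta$-almost surely. The laws $P_\theta$, $0\le\theta<1$, are therefore mutually singular, each has minimal period $1$, and $P$ is not ergodic under translation by $1$.*

(ii) *For every bounded interval $I=[t,t')$, under $P$ and under every $P_\theta$,*
$$\mathbb E\big(\#(X\cap I)-|I|\big)^2\le(1+2\sigma)^2.$$

(iii) *There is a bounded local observable $f$ such that $\mathbb E_P[f(X)f(X-n-t)]$ converges, as the integer $n\to\infty$, to a non-constant $1$-periodic function of $t$.*

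(iv) *If $2\pi^2\sigma^2<1$, the one-particle density of $P_\theta$ is not constant. Its first Fourier coefficient has modulus at least $1-2\pi^2\sigma^2$.*

*Proof.* (i) Consider the integrator
$$z(t)=t-\#(X\cap[0,t))\ \in\ t+\mathbb Z.$$
Let $\xi_0<\xi_1<\cdots$ be the points of $X$ in $[0,\infty)$, so that $z(\xi_j)=\xi_j-j$. Put
$$\Theta(X)=\lim_{L\to\infty}\frac1L\sum_{j<L}z(\xi_j)\pmod 1,$$
and $\Theta=0$ if the limit does not exist.

A change of $X$ in a bounded set alters $z(t)$, for all large $t$, by a fixed integer. So $\Theta$ is tail-measurable. Under $P_\theta$, let $J$ be the label of $\xi_0$. Then $z(\xi_j)=J+\theta+u_{J+j}$, and the ergodic theorem gives $\Theta=\theta$. Finally, under $P$ the function $\Theta$ is uniformly distributed and almost surely invariant under translation by $1$.

(ii) Let $n(t)=\min\{j:x_j\ge t\}$. Then $n(t)>j$ if and only if $u_j<t-\theta-j$. By stationarity, $n(t)$ has the law of $\lceil t-\theta-u_0\rceil$. Therefore
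$$\|n(t)-(t-\theta+\tfrac12)\|_2\le\sigma+\tfrac12.$$
Now use $\#(X\cap I)=n(t')-n(t)$.

(iii) Laplace functionals determine a point process, and $P_0\neq P_{1/2}$. So there is a continuous, compactly supported $\varphi\ge0$ such that, for $f(X)=\exp(-\sum_{x\in X}\varphi(x))$, the continuous periodic function $m(\theta)=\mathbb E_{P_\theta}f$ is not constant. By mixing, the limit in question is $\int_0^1m(\theta)m(\theta-t)\,d\theta$. Its Fourier coefficients are the squared moduli of those of $m$.

(iv) The modulus of the coefficient is $|\mathbb Ee^{2\pi\mathrm iu_0}|\ge\mathbb E\cos2\pi u_0\ge1-2\pi^2\sigma^2$. ∎

## 3 Main Results: Classical Gases

We first prove the regulation estimate. We then use it twice: to rule out a fluid limit, and to show that there is only one crystalline limit.

### 3.1 Comparison with the Harmonic Chain

At $u=0$, the form (2) has eigenvectors $(\cos jk)_j$ and $(\sin jk)_j$, with eigenvalue
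$$\omega(k)^2=2\sum_{n\ge1}g''(n)(1-\cos nk).$$
Keep only the terms $n\le\pi/|k|$, for which $1-\cos nk\ge2n^2k^2/\pi^2$. This gives
$$\omega(k)^2\ge\frac{4(1+s)k^2}{\pi^2}\sum_{n\le\pi/|k|}n^{-s}\ge c|k|^{1+s},\qquad0<|k|\le\pi. \tag{5}$$

The Hessian (2) degenerates where gaps are large, so it admits no pointwise comparison with its value at $0$ that is uniform in $N$. A comparison on average is enough.

Call a smooth function $U$ on $\mathbb D_N$ *$\gamma$-admissible*, for $\gamma>0$, if it is bounded below, $\tau$-invariant, and satisfies $\nabla^2U\ge\gamma\nabla^2H_N$.

**Lemma 5.** *Let $-1<s<1$ and let $U$ be $\gamma$-admissible. Take expectations under any $\tau$-invariant log-concave probability measure on $\mathbb D_N$.*

(i) *Let $a$ be a multiple of $(\cos jk)_j$ or $(\sin jk)_j$, with $k\neq0$. Then $A=a\cdot u$ has a majorant with*
$$\mathbb ER\le\frac{\Gamma(3+s)}{\gamma\,\omega(k)^2}\,|a|^2.$$

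(ii) *For a test function $F$ and $a\in\mathbb R^N$, the function $A=\sum_ja_jF_j$ has a majorant with $\mathbb ER\le C|a|^2$. Also $|\nabla A|^2\le C|a|^2$.*

*Proof.* Invariance under $\tau$ and $\sum u_j=0$ give $\mathbb Eu_j=0$. So $x_{i+n}-x_i$ is a positive affine function of $u$ with mean exactly $n$. By L1 and L2,
$$\mathbb E\,\frac{g''(n)}{g''(x_{i+n}-x_i)}=\mathbb E\Big(\frac{x_{i+n}-x_i}n\Big)^{2+s}\le\Gamma(3+s). \tag{6}$$

(i) The eigenvalue equation reads
$$a\cdot v=\omega(k)^{-2}\sum_{i,n}g''(n)(a_{i+n}-a_i)(v_{i+n}-v_i).$$
Apply Cauchy–Schwarz with the weights in (2). This gives the majorant
$$R=\frac1{\gamma\,\omega(k)^4}\sum_{i,n}g''(n)(a_{i+n}-a_i)^2\,\frac{g''(n)}{g''(x_{i+n}-x_i)}.$$
It is bounded and continuous because $x_{i+n}-x_i\le nN$. Now use (6) and
$$\sum_{i,n}g''(n)(a_{i+n}-a_i)^2=\omega(k)^2|a|^2.$$

(ii) We have $\nabla A\cdot v=\sum_ib_i(v_{i+1}-v_i)$, where the $b_i$ are continuous and $|b_i|\le C\sum_{j=i-\ell+1}^i|a_j|$. This bounds $|\nabla A|^2$. The terms $n=1$ of (2) give the majorant $R=\gamma^{-1}\sum_ib_i^2/g''(y_i)$, and (6) bounds its mean. ∎

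The next lemma turns variance bounds into crystals.

**Lemma 6.** *Let $\mu_N$ be $\tau$-invariant log-concave probability measures on $\mathbb D_N$. Assume:*

- **H1.** *$\mathbb E|\hat u(k)|^2\le S(k)$ for $k\ne0$. Here $S$ does not depend on $N$, is continuous on $0<|k|\le\pi$, and satisfies $S(k)\le C|k|^{-\alpha}$ for some $0<\alpha<1$.*
- **H2.** *$\operatorname{Var}\sum_ja_jF_j\le C|a|^2$ for every test function $F$.*

*Then $\sup_N\mathbb Eu_0^2<\infty$, so the sequence $(\mu_N)$ is tight. Every weak limit point $\mu$ is a crystal with*
$$\sigma^2\le\frac1{2\pi}\int_{-\pi}^\pi S(k)\,dk.$$
*Along the same subsequence, $P^N$ converges to the mixture (4).*

*Proof.* By $\tau$-invariance, distinct Fourier modes are orthogonal in $L^2(\mu_N)$. Also $\hat u(0)=0$. Hence
$$\mathbb Eu_0^2\le\frac1N\sum_{k\ne0}S(k)\longrightarrow\frac1{2\pi}\int_{-\pi}^\pi S(k)\,dk.$$
Similarly, for $\bar u_L=L^{-1}\sum_{j=0}^{L-1}u_j$,
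$$\mathbb E\bar u_L^2\le\frac CN\sum_{k\ne0}|k|^{-\alpha}\min\Big\{1,\frac{\pi^2}{L^2k^2}\Big\}\le CL^{\alpha-1}. \tag{7}$$
The last step compares the sum of a decreasing function with its integral, so it is uniform in $N$.

Let $\mu$ be a limit point. It is $\tau$-invariant and centred. It inherits the bound on $\sigma^2$, the bound (7), and H2 for finitely supported $a$. The gap $y_0$ is non-negative and log-concave with mean $1$, so by L1 it has no atom at $0$.

It remains to prove mixing. By (7),
$$u_0=\lim_{L\to\infty}(u_0-\bar u_L)\quad\text{in }L^2(\mu), \tag{8}$$
and $u_0-\bar u_L$ is a fixed function of the gaps. So the gaps generate the whole $\sigma$-algebra modulo null sets, and the functions $F_j$ span a dense subspace of $L^2(\mu)$.

By H2, the spectral measure of $F_0-\mathbb EF_0$ has a bounded density. The Riemann–Lebesgue lemma then gives $F_n\to\mathbb EF_0$ weakly in $L^2(\mu)$. By density, $\tau$ is mixing.

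Finally, for each $K$, Chebyshev's inequality shows that $\sum_{|j|>J}\mathbb P(|x_j|\le K)\to0$ as $J\to\infty$, uniformly in $N$. Convergence of the finite-dimensional laws of $u$ therefore implies $P^N\to P$. ∎

### 3.2 Negative Results: Loss of Ergodicity at Every Temperature

**Theorem 7.** *Let $-1<s<0$ and $\beta>0$. The laws (3) of the classical gas are tight, and each of their limit points is a crystal with*
$$\sigma^2\le\frac{\Gamma(3+s)}{2\pi\beta}\int_{-\pi}^\pi\frac{dk}{\omega(k)^2}<\infty. \tag{9}$$
*Every limit point of $P^N$ is of the form (4), and Proposition 4 applies to it. In particular, it has bounded number variance and long-range periodic order, and it is a mixture of mutually singular states of minimal period $1$.*

**Remark 8.** The finite systems are translation invariant, and so is their limit. What is lost is ergodicity: every realisation carries a phase $\Theta$ that no local change can alter. The range of $s$ cannot be extended upwards, since the fluctuations are unbounded for $0\le s<1$.

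*Proof.* Let $U$ be $\gamma$-admissible. The probability measure proportional to $e^{-U}$ is log-concave and $\tau$-invariant. Apply L3 and Lemma 5(i) to the real and imaginary parts of $\hat u(k)$. Both are centred, and their coefficient vectors have squared norms adding up to $1$. We obtain
$$\mathbb E|\hat u(k)|^2\le\frac{\Gamma(3+s)}{\gamma\,\omega(k)^2}. \tag{10}$$
By (5), this is H1 with $\alpha=1+s<1$. Likewise, L3 and Lemma 5(ii) give H2. Take $U=\beta H_N$ and $\gamma=\beta$, and apply Lemma 6. ∎

**Example.** Let $s=-1/2$, so that $g(x)=-2\sqrt{|x|}$. In (5), use $\sum_{n\le M}\sqrt n\ge\frac23M^{3/2}$ with $M=\lfloor\pi/|k|\rfloor\ge\pi/(2|k|)$. This gives $\omega(k)^2\ge\frac{\sqrt2}3\sqrt{|k|/\pi}$, and then (9) gives $\sigma^2\le6/\beta$. The number of particles in an interval of any length has variance at most $(1+2\sqrt{6/\beta})^2$. The density is non-constant for $\beta\ge120$.

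As a heuristic, Gaussian displacements would give a first Bragg peak of intensity $e^{-4\pi^2\sigma^2}$. This is about $5\cdot10^{-5}$ already at $\sigma=1/2$, which may explain why simulations suggest a fluid.

### 3.3 Positive Results: A Unique Crystal

We now show that the limit does not depend on the subsequence.

**Theorem 9.** *Let $-1<s<0$ and $\beta>0$. Then $\mu_N$ converges to a crystal $\mu$ as $N\to\infty$, and $P^N\to\int_0^1P_\theta\,d\theta$.*

*Proof.* By (8), a limit point is determined by the law of its gaps. It therefore suffices to show that $\mathbb E_{\mu_N}F_0$ converges for every test function $F$. We do this by differentiating a free energy.

*Step 1: small perturbations.* Put
$$U_{N,t}=\beta H_N+t\sum_{j=0}^{N-1}F_j.$$
If $F$ is supported in $[-K,K]^\ell$, then
$$\Big|\sum_j\nabla^2F_j(v,v)\Big|\le C\sum_i\mathbf 1_{\{y_i\le K\}}(v_{i+1}-v_i)^2\le\frac C{g''(K)}\nabla^2H_N(v,v).$$
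So there is $t_0>0$, independent of $N$, such that $U_{N,t}$ is $\beta/2$-admissible for $|t|\le t_0$. We consider only such $t$.

Use the coordinates $d_j=u_j-u_0$, and define
$$e_N(t)=-\log\int e^{-U_{N,t}}\,\mathrm dd_1\cdots \mathrm dd_{N-1}.$$
Let $\mu_{N,t}$ be the corresponding probability measure. The domain has volume $N^{N-1}/(N-1)!\le e^N$, and $H_N\ge0$. Hence $e_N(t)\ge-CN$.

By L3 and Lemma 5(ii), $|e_N''(t)|=\operatorname{Var}_{\mu_{N,t}}\sum_jF_j\le CN$. Therefore
$$\big|e_N(t)-e_N(0)-tN\,\mathbb E_{\mu_N}F_0\big|\le CNt^2. \tag{11}$$
Summing (10) over $k$ also gives
$$\mathbb E_{\mu_{N,t}}d_j^2\le C\qquad\text{for all }j. \tag{12}$$

*Step 2: gluing.* We claim that $e_N(t)/N$ converges. Let $M=q(N+1)+r$ with $q\ge1$ and $0\le r\le N$.

The function $U_{M,t}$ depends only on differences. It is thus defined for every $M$-periodic sequence $w$ such that $i+w_i$ is strictly increasing. For any probability density $\varrho$ on such sequences with $0<w_0<1$, Jensen's inequality gives
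$$e_M(t)\le\mathcal I(\varrho)+\mathbb E_\varrho U_{M,t},\qquad\mathcal I(\varrho)=\int\varrho\log\varrho. \tag{13}$$

We construct $\varrho$ as follows. Fix a smooth $\chi\ge0$ with compact support in $(0,\frac14)$ and $\int\chi^2=1$. For $0\le p<q$, the labels $p(N+1)+j$ with $0\le j<N$ form a *block*. The other $q+r$ labels are *spacers*.

- On a block, put $w_{p(N+1)+j}=\eta+d_j$, where $d$ has law $\mu_{N,t}$ and $\eta$ has density $\chi^2$.
- At a spacer, put $w_i=\frac12+\eta$, where $\eta$ has density $\chi^2$.

Independent copies of $d$ and $\eta$ are used for each block and each spacer.

The particles of a block with first label $i_0$ lie in $(i_0,i_0+N+\frac14)$. A spacer with label $i$ lies in $(i+\frac12,i+\frac34)$. So the particles are correctly ordered, and two particles that are not in the same block are at least $\frac14$ apart. Periodic copies of a block count as different blocks.

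On a block, the map $(\eta,d)\mapsto w$ has Jacobian $1$. By independence,
$$\mathcal I(\varrho)\le q\big(e_N(t)-\mathbb E_{\mu_{N,t}}U_{N,t}\big)+C(q+r). \tag{14}$$

We turn to the energy. Since $W_n\ge0$, the pairs inside one block contribute at most $\beta H_N$, evaluated at that block's copy of $d$. The sum of the terms $tF_j$ differs from the corresponding sums for the $q$ copies by at most $C(q+r)$.

For the remaining pairs, put $b=\max\{\frac12,-s\}<1$. We have
$$W_n(z)\le Cn^{b-2}z^2\qquad\text{whenever }n+z\ge\tfrac14. \tag{15}$$
Indeed, if $z\ge-n/2$, then $W_n(z)\le\frac12g''(n/2)z^2$. Otherwise $z^2\ge n^2/4$, and
$$W_n(z)=\int_{n+z}^n(y-n-z)\,g''(y)\,dy\le\int_{1/4}^ny\,g''(y)\,dy\le Cn^b.$$

For each $n$, at most $q(\min\{n,N\}+1)+r$ of the pairs $(i,i+n)$, $0\le i<M$, fail to lie in one block. By (12), $\mathbb Ew_i^2\le C$. By (15), the expected contribution of all such pairs is at most
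$$C\sum_{n\ge1}\big(q\min\{n,N\}+r\big)n^{b-2}\le C(qN^b+r).$$
Combining these bounds with (13) and (14), we find
$$e_M(t)\le q\big(e_N(t)+CN^b\big)+Cr.$$
Letting $M\to\infty$ gives
$$\limsup_{M\to\infty}\frac{e_M(t)}M\le\frac{e_N(t)+CN^b}{N+1}.$$
Now take the lower limit in $N$. Since $e_N(t)\ge-CN$, the sequence $e_N(t)/N$ has a finite limit.

*Step 3: differentiation.* By (11) and Step 2, the upper and lower limits of $\mathbb E_{\mu_N}F_0$ differ by at most $2Ct$, for every $0<t\le t_0$. So they coincide. ∎

The same estimate excludes any competing phase with the same free energy per particle.

**Corollary 10.** *Let $\nu_N$ be laws of $N$ points on $\mathbb R/N\mathbb Z$ whose relative entropy with respect to the classical gas is $o(N)$. Then, for every test function $F$,*
$$\mathbb E_{\nu_N}\frac1N\sum_{j=0}^{N-1}F_j\longrightarrow\mathbb E_\mu F_0.$$

*Proof.* The variational formula for relative entropy gives
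$$e_N(t)-e_N(0)\le t\,\mathbb E_{\nu_N}\sum_jF_j+o(N). \tag{16}$$
Combine this with (11), for both signs of $t$. Let $N\to\infty$ and then $t\to0$. ∎

## 4 Extensions: Quantum Ground States

Lemmas 5 and 6 do not require the measure to be a Gibbs measure, so they can be applied to the quantum gas. Consider
$$-\frac12\sum_{j=0}^{N-1}\partial_{x_j}^2+\beta\mathcal E_N \tag{17}$$
acting on symmetric functions on $(\mathbb R/N\mathbb Z)^N$, with Dirichlet conditions where two particles meet. Here $\beta>0$ is a coupling constant. For a gas of density $\rho$, scaling makes $\beta$ proportional to $\rho^{s-2}$.

This describes impenetrable bosons. The position law is the same as for spinless fermions, with periodic conditions for odd $N$ and antiperiodic conditions for even $N$ (Girardeau, 1960).

For admissible $U$, let $\mathcal K=-\frac12\Delta+U$ be the Dirichlet operator on $\mathbb D_N$, defined by its quadratic form. It has compact resolvent and a unique positive normalised ground state $\psi$. By uniqueness, $\psi$ is $\tau$-invariant.

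In the coordinates (1), the centre of mass separates. For $U=\beta H_N$, the function $\psi(u)$ is a positive eigenfunction of (17), and hence its ground state. So the position law is again $P^N$, now with $\mu_N=\psi^2du$.

We need a substitute for L3.

**Lemma 11.** *Let $U$ be admissible. Then $\psi^2du$ is log-concave. Let $A$ be smooth with bounded gradient and with majorant $R$, and let $e(t)$ be the lowest eigenvalue of $\mathcal K+tA$. With expectations under $\psi^2du$,*
$$e'(0)=\mathbb EA,\qquad0\le-e''(0)\le\mathbb ER,\qquad(\operatorname{Var}A)^2\le\tfrac14\,\mathbb E|\nabla A|^2\;\mathbb ER.$$

*Proof.* Let $\kappa$ be the spectral measure of $\mathcal K-e(0)$ in the vector $(A-\mathbb EA)\psi$. Its total mass is $\operatorname{Var}A$. Perturbation theory for a simple eigenvalue and integration by parts give
$$e'(0)=\mathbb EA,\qquad-e''(0)=2\int\lambda^{-1}d\kappa,\qquad\int\lambda\,d\kappa=\tfrac12\mathbb E|\nabla A|^2.$$
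By Cauchy–Schwarz, it remains to prove log-concavity and the bound $2\int\lambda^{-1}d\kappa\le\mathbb ER$.

Set $U=+\infty$ outside $\mathbb D_N$, and fix integers $T>L>0$. Let $(B_t)_{|t|\le T}$ be Brownian motion in the hyperplane, with $B_{-T}$ uniform on $\mathbb D_N$. Weight its law by $\exp(-\int_{-T}^TU(B_t)\,dt)$ and normalise.

Consider also the discretised weight $\exp(-\delta\sum_{|l\delta|\le T}U(B_{l\delta}))$, with $\delta=2^{-m}$. These weights are uniformly bounded and converge almost surely to the continuous one. For paths that stay in $\mathbb D_N$, this follows from continuity. Almost every other path spends an interval of time outside the closed simplex, so its discretised weight is eventually zero. The weighted laws therefore converge in total variation.

Under the discretised law, the vector $(B_{l\delta})_l$ has density proportional to
$$\exp\Big(-\delta\sum_lU(B_{l\delta})-\frac1{2\delta}\sum_l|B_{(l+1)\delta}-B_{l\delta}|^2\Big).$$
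This density is log-concave, so the law of $B_0$ is log-concave by L1. The Hessian of its negative logarithm dominates the block-diagonal matrix with blocks $\delta\nabla^2U(B_{l\delta})$. Cauchy–Schwarz and L3 give
$$\operatorname{Var}\Big(\delta\sum_{0\le l\delta<L}A(B_{l\delta})\Big)\le\delta\sum_{0\le l\delta<L}\mathbb ER(B_{l\delta}).$$

Let $\delta\to0$, and then $T\to\infty$. The function $e^{-T(\mathcal K-e(0))}1$ converges in $L^2$ to a positive multiple of $\psi$. By the Feynman–Kac formula, the law of $(B_t)_{0\le t\le L}$ therefore converges in total variation to that of the stationary ground-state process. This process has marginal $\psi^2du$, and
$$\operatorname{Cov}\big(A(B_t),A(B_{t'})\big)=\int e^{-\lambda|t-t'|}\,d\kappa(\lambda).$$
So $\psi^2du$ is log-concave by L1, and
$$\int_0^L\!\!\int_0^L\!\!\int e^{-\lambda|t-t'|}\,d\kappa(\lambda)\,dt\,dt'\le L\,\mathbb ER.$$
Divide by $L$ and let $L\to\infty$. ∎

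**Theorem 12.** *Let $-1<s<1$ and $\beta>0$, and let $\mu_N$ be the law of the displacements in the ground state of (17). Then $\mu_N$ converges to a crystal $\mu$ with*
$$\sigma^2\le\frac1{4\pi}\sqrt{\frac{\Gamma(3+s)}\beta}\int_{-\pi}^\pi\frac{dk}{\omega(k)}<\infty.$$
*Moreover $P^N\to\int_0^1P_\theta\,d\theta$, and Proposition 4 applies to the limit. The conclusion of Corollary 10 holds for the position laws of any normalised wave functions whose energy exceeds the ground-state energy by $o(N)$.*

*Proof.* Let $U$ be $\gamma$-admissible. By Lemma 11, the measure $\psi^2du$ is log-concave, so Lemma 5 applies to it. Together the two lemmas give H2 and
$$\mathbb E|\hat u(k)|^2\le\frac1{2\,\omega(k)}\sqrt{\frac{\Gamma(3+s)}\gamma}. \tag{18}$$
By (5), this is H1 with $\alpha=(1+s)/2<1$. Lemma 6 shows that every limit point is a crystal obeying the stated bound.

For convergence we follow the proof of Theorem 9. Now $e_N(t)$ is the lowest eigenvalue of $-\frac12\Delta+U_{N,t}$ on $\mathbb D_N$, and $\mu_{N,t}$ is the square of its ground state. The admissibility of $U_{N,t}$ and the bound (15) hold for all $-1<s<1$, with the same proofs. Clearly $e_N(t)\ge-CN$. Estimate (11) follows from Lemma 11 and Lemma 5(ii), and (12) follows from (18).

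It remains to check (13) and (14), with the entropy replaced by the kinetic energy
$$\mathcal I(\varrho)=\tfrac12\int|\nabla\sqrt\varrho|^2.$$

The ordered sequences $w$ form the orthogonal product of $\mathbb D_M$ with the line of constant sequences. Drop the derivative along that line and apply the Rayleigh–Ritz inequality on each slice. This gives (13).

For (14), note that $\sqrt\varrho$ is a product over blocks and spacers, so its kinetic energy is additive. A spacer contributes $\frac12\int\chi'^2$. The factor of a block is $\chi(\eta)\phi(d)$, where $\eta$ is the first coordinate of the block and $\phi$ is the ground state, normalised in the coordinates $d$. It satisfies the Dirichlet condition because $\phi$ does. The cross term in its kinetic energy contains the factor $\int\chi\chi'=0$. The block therefore contributes exactly
$$e_N(t)-\mathbb E_{\mu_{N,t}}U_{N,t}+\tfrac12\int\chi'^2,$$
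which proves (14). The rest of the proof of Theorem 9 is unchanged.

Finally, for wave functions of energy $e_N(0)+o(N)$, the Rayleigh–Ritz inequality gives (16). The last assertion follows as in Corollary 10. ∎

## 5 Conclusions and Further Work

A one-dimensional gas contains an integrator with integer-valued inputs, and it crystallises once the interaction regulates that integrator. We have shown that this happens whenever the harmonic approximation has finite displacement variance. For the classical Riesz gas this covers all $-1<s<0$ and all temperatures, so the proposed melting transition does not occur. For the quantum ground state it covers all $-1<s<1$ and all densities.

Two questions are not answered here. The first is whether the one-particle density is non-constant for every $\beta$, and not only for large $\beta$. The second is whether the quantum crystal disappears exactly at $s=1$.
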